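\documentclass[oneside,leqno,11pt]{amsart}

\usepackage[marginratio=1:1]{geometry}
\usepackage{amssymb,mathpazo}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{claim*}{Claim}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{claimproof}
  {\begin{proof}[Proof of Claim]\renewcommand{\qedsymbol}{$\dashv$}}
  {\end{proof}}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\EL}{EL}

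\title[Profinite actions and universal Borel actions]{Profinite actions
  and universal Borel actions of groups without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  Dougherty, Jackson and Kechris proved that every countable group with
  a nonabelian free subgroup has a Borel action whose orbit equivalence
  relation is \emph{universal}.  Later, Thomas asked whether any other
  group has one.  We prove that a group with a universal action has a
  finitely generated subgroup which involves every finite group.  This
  rules out the free Burnside groups, all groups satisfying a law, all
  $p$-groups, and the groups of piecewise projective homeomorphisms of
  the line.  The proof is a rigidity theorem for a profinite action
  which \emph{needs no freeness assumption} on the target.  We also
  settle Thomas's question modulo null sets: there is a two-generator
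  \emph{torsion} group to whose shift action every countable Borel
  equivalence relation is reducible almost everywhere.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{adamskechris}, \cite{torsionfree} and \cite{coskey}, one
countable Borel equivalence relation is shown to be more complex than
another by recovering information about the acting groups from a
reduction.  We shall be concerned with two questions raised by this
method:
\begin{itemize}
\item what can be recovered when the target action is not free, and
\item which groups have actions of the greatest possible complexity?
\end{itemize}
Our main tool for both is a profinite action of a group with
property~(T).

We begin with the terminology; a general reference is \cite{kechris}.
A Borel equivalence relation on a standard Borel space is
\emph{countable} iff its classes are countable.  By \cite{feldmanmoore},
these are exactly the orbit equivalence relations of Borel actions of
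countable groups.  If $E,F$ are equivalence relations on $X,Y$, then a
Borel map $f\colon X\to Y$ is a \emph{homomorphism} iff
\[x\mathrel{E}x'\implies f(x)\mathrel{F}f(x')\;,
\]
and a \emph{reduction} iff the converse implication holds as well.  A
countable Borel equivalence relation $F$ is \emph{universal} iff every
countable Borel equivalence relation $E$ has a reduction to $F$.  There
are two standard weakenings of this notion.  We call $F$ \emph{weakly
  universal} iff every such $E$ has a countable-to-one homomorphism to
$F$.  We call $F$ \emph{measure universal} iff for every such $E$ and
every Borel probability measure on its domain, the restriction of $E$ to
some conull Borel set has a reduction to $F$ (see \cite{marks} and
\cite{conleymiller}).

A typical application of the method concerns torsion-free abelian
groups.

\begin{thm*}[\cite{coskey}]
  If $m,n\geq3$ and $p,q$ are distinct primes, then the isomorphism
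  relation for $p$-local torsion-free abelian groups of rank $m$ is not
  Borel reducible to that for $q$-local torsion-free abelian groups of
  rank $n$.
\end{thm*}

Coskey's proof uses Ioana's superrigidity theorem \cite{ioana}, which
turns a homomorphism from a profinite action of a Kazhdan group to a
\emph{free} action into a virtual homomorphism of the acting groups.  Much of
the work lies in exchanging the target for a free action, and this is
possible because the stabilizers have an algebraic description.  For
arbitrary stabilizers no such exchange is possible.  Indeed, Thomas
\cite{popa} showed that a relation which is \emph{essentially free}
(that is, reducible to a free action of a countable group) is never
universal, while on the other hand we have the following.

\begin{thm*}[\cite{djk}]
  If the countable group $G$ has a nonabelian free subgroup, then the
  shift action $G\actson(2^\NN)^G$ induces a universal equivalence
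  relation.
\end{thm*}

A countable group is said to be \emph{action universal} iff it has a
Borel action whose orbit equivalence relation is universal.  No amenable
group is action universal, and Thomas raised the following analog of von
Neumann's problem.

\begin{question*}[\cite{thomas}]
  Must an action universal group have a nonabelian free subgroup?
\end{question*}

In the same paper, Thomas found nonamenable groups which are not action
universal, by showing that all of their actions are essentially free.
He also showed that this approach cannot succeed for the free Burnside
groups $B(2,n)$ of large odd exponent, since these have actions which
are not essentially free.  To our knowledge it has remained open whether
$B(2,n)$ is action universal.  Marks \cite{marks} gave a positive answer
to the question under the additional requirement that the reductions be
\emph{uniform} with respect to the group actions.

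Recall that a group $Q$ is \emph{involved} in $G$ iff $Q$ is a quotient
of a subgroup of $G$.  Our results are as follows.

\begin{thm*}\mbox{}
  \begin{enumerate}
  \item[\textbf{A.}] Suppose that a Borel action of the countable group
    $G$ induces a universal, weakly universal, or measure universal
    equivalence relation.  Then some finitely generated subgroup of $G$
    involves every finite group.
  \item[\textbf{B.}] There is a two-generator torsion group $G$ such
    that the shift action $G\actson(2^\NN)^G$ induces a measure
    universal equivalence relation.
  \end{enumerate}
\end{thm*}

Theorem~A disposes of the free Burnside groups, and with them of the
other classical families of nonamenable groups without free subgroups:
the groups satisfying a law \cite{adian,olssapir}, the Golod--Shafarevich
$p$-groups \cite{ershov}, and the piecewise projective groups of Monod
and Lodha--Moore \cite{monod,lodhamoore}.  A single profinite action
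serves as the obstruction in every case.

Theorem~B says that, up to null sets, the answer to Thomas's question is
nevertheless \emph{no}.  It may be compared with the theorem of Gaboriau
and Lyons \cite{gl}, by which every nonamenable group has an action whose
orbits contain those of \emph{some} free action of a nonabelian free
group, almost everywhere.  Here one torsion group accounts for
\emph{every} countable Borel equivalence relation and every measure.  In
particular, free subgroups cannot be extracted from universality by an
argument which ignores null sets.  Theorem~A will be proved as
Corollary~\ref{cor_A}, and Theorem~B as Corollary~\ref{cor_B}.  We do not
settle Thomas's question in its purely Borel form, and the following case
of it seems the most pressing.

\begin{question*}
  Is the equivalence relation in Theorem~B universal?
\end{question*}

In Section~2 we construct the profinite action, and in Section~3 we prove
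that it is rigid with respect to arbitrary, possibly non-free, target
actions.  Section~4 is independent of these; there we use small
cancellation theory to extend certain partial actions to actions of a
torsion group.  In Section~5 we deduce Theorems~A and B.

\section{A profinite action with many symmetries}

In this section, we define a Kazhdan group $\Gamma$ which lies between
the direct sum and the direct product of a sequence of finite simple
groups.  Groups of this kind were used by Kassabov and Nikolov
\cite{kassabov,kn}.  What matters for us is that the translation action
of $\Gamma$ commutes with arbitrarily large finite groups of
transformations which preserve every orbit and are close to the identity.

For each prime $p$, let $M_p$ be the ring of $p\times p$ matrices over
$\FF_2$.  Let $\sigma_p\in M_p$ be the permutation matrix of a $p$-cycle,
and let $e_p\in M_p$ be a diagonal matrix unit.  Let $R$ be the unital
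subring of $\prod_pM_p$ generated by $\sigma=(\sigma_p)$, $\sigma^{-1}$
and $e=(e_p)$.  We put
\[K_p=\GL_3(M_p)=\SL_{3p}(\FF_2)\;,\qquad K=\prod_pK_p\;,\qquad
\Gamma=\EL_3(R)\leq K\;,
\]
where $\EL_3(R)$ is the group generated by the elementary matrices over
$R$.  We write $\mu$ for the Haar probability measure on $K$, and
$K_{>p_0}$ for the open subgroup $\prod_{p>p_0}K_p$.

\begin{lem}
  \label{lem_gamma}
  The group $\Gamma$ has property~(T) and contains $\bigoplus_pK_p$.
\end{lem}

\begin{proof}
  Ershov and Jaikin-Zapirain \cite[Theorem~1.1]{ej} proved that
  $\EL_3(R)$ has property~(T) for every finitely generated unital ring
  $R$.  For the second statement, note that $e\sigma^pe$ equals $e_p$ in
  coordinate $p$ and vanishes in all other coordinates.  Multiplying it
  on either side by powers of $\sigma$, we obtain all of the matrix units
  in coordinate $p$, and so $\bigoplus_pM_p\subset R$.  Thus $\Gamma$
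  contains each elementary matrix of $\SL_{3p}(\FF_2)$ whose off-diagonal
  entry lies outside of the three diagonal blocks.  The remaining
  elementary matrices are commutators of these, so $K_p\leq\Gamma$.
\end{proof}

In particular $\Gamma$ is dense in $K$, and so the left translation
action $\Gamma\actson K$ is free, ergodic and profinite.  We denote its
orbit equivalence relation by $E_\Gamma$.

We shall use property~(T) in the following form, which follows from
\cite[Proposition~1.1.9]{bhv}.  There is a finite set $S\subset\Gamma$,
fixed from now on, such that for every $\delta>0$ there exists
$\epsilon>0$ with the following property: if $\phi\colon\Gamma\to[0,1]$
is positive definite, $\phi(1)=1$, and $\phi\geq1-\epsilon$ on $S$, then
$\phi\geq1-\delta$ everywhere.  The next lemma applies this to the
positive definite functions studied in \cite{ikt}, in order to pass from
left translations to right translations.

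\begin{lem}
  \label{lem_right}
  For every $\delta>0$ there exists $\epsilon>0$ such that if $F$ is a
  Borel equivalence relation on $K$ and
  \[\mu\{x\mid x\mathrel{F}sx\}\geq1-\epsilon\quad\text{for all }s\in S\;,
  \]
  then $\mu\{x\mid x\mathrel{F}xk\}\geq1-\delta$ for all
  $k\in\bigoplus_pK_p$.
\end{lem}

\begin{proof}
  Let $\phi(\gamma)=\mu\{x\mid x\mathrel{F}\gamma x\}$.  Then
  $\phi(\gamma_i\gamma_j^{-1})=\mu\{x\mid\gamma_ix\mathrel{F}\gamma_jx\}$.
  Since the characteristic function of an equivalence relation is a
  positive semidefinite kernel, $\phi$ is positive definite.  So for a
  suitable $\epsilon$ depending only on $\delta$, the hypothesis gives
  $\phi\geq1-\delta/2$ on all of $\Gamma$.

  Given $k$, let $L$ be a product of finitely many of the $K_p$ such that
  $k\in L$, and let $\nu$ be the uniform probability measure on $L$.  We
  have $L\leq\Gamma$, and $Lx=xL$ for every $x\in K$.  Hence
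  \[(\mu\times\nu)\{(x,l)\mid x\mathrel{F}xl\}
  =\frac1{|L|}\sum_{\gamma\in L}\phi(\gamma)\geq1-\delta/2\;.
  \]
  The map $(x,l)\mapsto(xk,k^{-1}l)$ preserves $\mu\times\nu$, so we also
  have $xk\mathrel{F}xl$ on a set of measure at least $1-\delta/2$.
  Where both relations hold, we have $x\mathrel{F}xk$.
\end{proof}

We shall also need a good supply of finite subgroups.  For this we use a
theorem of Liebeck and Shalev \cite[Theorem~1.1]{ls}: there is a constant
$c$ such that if $T$ is a nontrivial conjugacy class of a nonabelian
finite simple group $L$, then $T^n=L$ for all
$n\geq c\log|L|/\log|T|$.

\begin{lem}
  \label{lem_embed}
  There is a positive integer $C$ with the following property.  Suppose
  that $Q$ is a finite group, $t\in Q$ has order $2$, and $L$ is the
  product of a nonempty finite set of groups $K_p$ with $p\geq|Q|$.  Then
  there is an embedding $\rho\colon Q\to L$ such that every element of
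  $L$ is a product of $C$ conjugates of $\rho(t)$.
\end{lem}

\begin{proof}
  Working coordinatewise, we may suppose that $L=K_p$.  Let $d=3p$, and
  let $\rho$ be the sum of $\lfloor d/|Q|\rfloor$ copies of the regular
  representation of $Q$ over $\FF_2$ together with a trivial
  representation.  The rank $r$ of $\rho(t)-1$ satisfies
  $d/4\leq r\leq d/2$.  Every $r$-dimensional subspace of $\FF_2^d$ is
  the image of some conjugate of $\rho(t)-1$, so $\rho(t)$ has at least
  $2^{r(d-r)}\geq2^{3d^2/16}$ conjugates.  Since $K_p$ is simple and
  $|K_p|\leq2^{d^2}$, any integer $C\geq16c/3$ will do.
\end{proof}

\section{Rigidity without freeness}

We now prove the key result of the paper.  Ioana's theorem is proved by
comparing a cocycle with a slightly displaced copy of itself, and in
Furman's version \cite{furman} the displacement is a small right
translation.  We borrow this idea, but when the target is not free there
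need be no cocycle to compare.  Instead, we shall assemble finitely many
right translates of a homomorphism into a single tuple, and show that the
target group is forced to permute its entries.

As in \cite{coskey}, we say that $\Gamma\actson K$ is
\emph{$F$-ergodic} iff every Borel homomorphism from $E_\Gamma$ to $F$
maps a conull set into a single $F$-class.

\begin{thm}
  \label{thm_rigid}
  Let $G$ be a countable group, and suppose that no finitely generated
  subgroup of $G$ involves every finite group.  Let $E_G$ be the orbit
  equivalence relation of an arbitrary Borel action of $G$ on a standard
  Borel space $Y$.  Then $\Gamma\actson K$ is $E_G$-ergodic.
\end{thm}

\begin{proof}
  Suppose that $f\colon K\to Y$ is a Borel homomorphism which maps no
  conull set into a single orbit.  By ergodicity, every fiber of $f$ is
  null.  Let $C$ be as in Lemma~\ref{lem_embed}, let $\delta=1/(8C)$, and
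  let $\epsilon$ be given by Lemma~\ref{lem_right}.  For $s\in S$ and
  $g\in G$, put
  \[X_{s,g}=\{x\in K\mid f(sx)=gf(x)\}\;.
  \]
  For each $s$ these sets cover $K$, so there is a nonempty finite
  $D\subset G$ such that
  \begin{equation}
    \label{eqn_D}
    \mu\Bigl(\bigcup_{g\in D}X_{s,g}\Bigr)\geq1-\epsilon/2
    \quad\text{for all }s\in S\;.
  \end{equation}
  Let $G_0=\langle D\rangle$.  To reach a contradiction, we shall show
  that $G_0$ involves every finite group.  It is enough to show that it
  involves each alternating group $Q$ of degree at least $5$.

  Fix such a $Q$ and an element $t\in Q$ of order $2$.  Since translation
  is continuous in measure, there exists $p_0\geq|Q|$ such that
  \begin{equation}
    \label{eqn_small}
    \mu(X_{s,g}\mathbin{\triangle}X_{s,g}k)\leq\frac{\epsilon}{2|D||Q|}
    \quad\text{for all }s\in S,\ g\in D,\ k\in K_{>p_0}\;.
  \end{equation}
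  We first locate a copy of $Q$ among these small translations which is
  noticed by $f$.  Let $\psi(k)=\mu\{x\mid f(xk)\neq f(x)\}$.

  \begin{claim*}
    There is an embedding $\rho\colon Q\to\bigoplus_{p>p_0}K_p$ such that
    $\psi(\rho(t))>1/(2C)$.
  \end{claim*}

  \begin{claimproof}
    As $f_*\mu$ has no atoms, there is a finite Borel partition of $Y$
    whose preimages $Z_j$ each have measure less than $\mu(K_{>p_0})/2$.
    The function
    \[\theta(k)=\sum_j\mu(Z_j\cap Z_jk^{-1})
    \]
    is continuous and satisfies $\theta\geq1-\psi$.  Its integral over
    $K$ is $\sum_j\mu(Z_j)^2<\mu(K_{>p_0})/2$, and so $\theta<1/2$ on a
    nonempty open subset of $K_{>p_0}$.  Hence there is a product $L$ of
    finitely many $K_p$ with $p>p_0$, and an element $k\in L$, such that
    $\psi(k)>1/2$.

    Take $\rho\colon Q\to L$ as in Lemma~\ref{lem_embed}, and write $k$
    as a product of $C$ conjugates of $\rho(t)$.  Since
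    $\psi(k_1k_2)\leq\psi(k_1)+\psi(k_2)$, the value of $\psi$ at one of
    these conjugates exceeds $1/(2C)$.  Now replace $\rho$ by the
    corresponding conjugate embedding.
  \end{claimproof}

  From now on we identify $Q$ with $\rho(Q)$.  Define a Borel equivalence
  relation $F$ on $K$ by
  \[x\mathrel{F}y\iff(\exists g\in G_0)(\forall q\in Q)\;f(yq)=gf(xq)\;.
  \]
  If $g\in D$ and $xQ\subset X_{s,g}$, then $g$ witnesses that
  $x\mathrel{F}sx$.  So by \eqref{eqn_D} and \eqref{eqn_small}, we have
  $\mu\{x\mid x\mathrel{F}sx\}\geq1-\epsilon$ for all $s\in S$.
  Lemma~\ref{lem_right} now gives
  \begin{equation}
    \label{eqn_Q}
    \mu\{x\mid x\mathrel{F}xr\}\geq1-\delta\quad\text{for all }r\in Q\;.
  \end{equation}

  For $x\in K$, let $Q_x=\{r\in Q\mid x\mathrel{F}xr\}$.  This is a
  subgroup of $Q$.  Indeed, if $g$ and $g'$ witness that $r,r'\in Q_x$,
  then for all $q\in Q$ we have
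  \[gg'f(xq)=gf(xr'q)=f(xrr'q)\;.
  \]
  A proper subgroup omits at least half of $Q$, so it follows from
  \eqref{eqn_Q} that
  \[\mu\{x\mid Q_x\neq Q\}\leq2\delta<\psi(t)\;.
  \]
  Thus we can choose $x\in K$ such that $Q_x=Q$ and $f(xt)\neq f(x)$.

  Consider the finite set $\Omega=\{f(xq)\mid q\in Q\}$.  For each
  $r\in Q$, the rule $f(xq)\mapsto f(xrq)$ is the restriction to $\Omega$
  of an element of $G_0$, and in particular it is well-defined.  These
  maps form an action of $Q$ on $\Omega$.  The action is nontrivial
  because $t$ moves $f(x)$, and so it is faithful because $Q$ is simple.
  Therefore $Q$ embeds into the permutation group induced on $\Omega$ by
  its setwise stabilizer in $G_0$, and $Q$ is involved in $G_0$.
\end{proof}

\begin{rem}
  Nothing was assumed about the stabilizers of the action $G\actson Y$.
  They cannot be ignored in the conclusion, however: $Q$ is obtained as a
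  quotient of a subgroup of $G$, where the kernel is the pointwise
  stabilizer of $\Omega$.
\end{rem}

\section{Partial actions and torsion groups}

The goal of this section is Theorem~\ref{thm_complete}, which says that a
partial action extends to an action of a torsion group as soon as it has
no long periodic paths other than closed ones.  The group is built by the
familiar method of killing a high power of each element in turn (see
\cite{ols}).  Our task is to check that the powers can be chosen so as to
respect all of the partial actions at once.  The way that we modify a path
one relator at a time was suggested by Coulon's elementary moves for
Burnside groups \cite{coulon}.

Fix an alphabet $\cA=\{a_1,a_2,\ldots\}$ and let
$\cA_r=\{a_1,\ldots,a_r\}$.  \emph{Words} are formed from the letters and
their inverses, and need not be reduced.  A \emph{partial action} on a set
$X$ assigns to each letter a partial injection of $X$, and to its inverse
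the inverse map.  We write $x\cdot u$ for the result of applying the
letters of $u$ to $x$ from left to right, provided that each step is
defined.

\begin{defn}
  Let $\kappa$ be a function from words to positive integers.  A partial
  action is \emph{$\kappa$-bounded} iff whenever $x\cdot u^{\kappa(u)}$
  is defined, we have $x\cdot u^j=x$ for some $1\leq j\leq\kappa(u)$.
\end{defn}

\begin{thm}
  \label{thm_complete}
  For every $\kappa$ there is a torsion group $G$ generated by $\cA$ such
  that the following holds in every $\kappa$-bounded partial action: if
  $x\cdot u$ is defined and $u=1$ in $G$, then $x\cdot u=x$.
\end{thm}

We fix $\kappa$ for the rest of the section.  The induction will preserve
the following stronger property.  Here a word is \emph{geodesic} in a
group iff no shorter word represents the same element.

\begin{defn}
  A group $H$ generated by $\cA_r$ is \emph{convex} iff the following
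  holds in every $\kappa$-bounded partial action.  If $u,v$ are words over
  $\cA_r$ such that $x\cdot u$ is defined, $u=v$ in $H$, and $v$ is
  geodesic in $H$, then $x\cdot v$ is defined and equal to $x\cdot u$.
\end{defn}

Taking $v$ to be empty, we see in particular that $x\cdot u=x$ whenever
$x\cdot u$ is defined and $u=1$ in $H$.

\begin{lem}
  \label{lem_free}
  If $H=\langle\cA_r\rangle$ is convex, then so is
  $H*\langle a_{r+1}\rangle$.
\end{lem}

\begin{proof}
  Let $a=a_{r+1}$.  Suppose that $x\cdot u$ is defined, and write
  $u=u_0a^{\epsilon_1}u_1\cdots a^{\epsilon_\ell}u_\ell$ with
  $\epsilon_i=\pm1$ and each $u_i$ a word over $\cA_r$.  If $u_i=1$ in $H$
  and $\epsilon_{i+1}=-\epsilon_i$, then by convexity we can delete
  $a^{\epsilon_i}u_ia^{\epsilon_{i+1}}$ without changing $x\cdot u$.  So
  we may suppose that this does not occur.  By the normal form theorem,
  any geodesic word for $u$ is then of the form
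  $v_0a^{\epsilon_1}v_1\cdots a^{\epsilon_\ell}v_\ell$, where $v_i$ is a
  geodesic word for $u_i$ in $H$.  It remains to apply the convexity of
  $H$ to each $u_i$.
\end{proof}

To add a relation, we need Greendlinger's lemma over hyperbolic groups.
The following is the case of a single relator which is a high power.
Distances are measured in the Cayley graph, and $|g|$ denotes word length.

\begin{thm}[{\cite[Lemmas~4.1, 6.6 and 6.7]{ols}; see also \cite{delzant}}]
  \label{thm_green}
  Let $H$ be a non-elementary hyperbolic group with a fixed finite
  generating set, and let $h\in H$ have infinite order.  There exist a
  positive power $w$ of $h$ and a constant $b$ such that for all
  sufficiently large $n$:
  \begin{itemize}
  \item the quotient $H/\ncl{w^n}$ is hyperbolic, and
  \item if $1\neq z\in\ncl{w^n}$, then for any geodesic from $1$ to $z$
    there exist $g\in H$ and an integer $m$ with $0.9n\leq|m|\leq n$, such
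    that the geodesic passes within $b$ of $g$ and afterwards within $b$
    of $gw^m$.
  \end{itemize}
\end{thm}

We shall also use the basic geometry of hyperbolic groups
\cite[Chapters~III.H and III.$\Gamma$]{bh}.  Triangles are slim, and the
sequence $(w^i)$ is a quasi-geodesic.  So by the Morse lemma, the set
$\{w^i\mid0\leq i\leq m\}$ lies at bounded Hausdorff distance from any
geodesic with the same endpoints.  It follows that $|w^i|$ is additive in
$i\geq0$ up to a bounded error, whence
\begin{equation}
  \label{eqn_length}
  |w^i|=\lambda|i|+O(1)\quad\text{for some }\lambda>0\;.
\end{equation}
Here and below, the constants in $O(1)$ depend only on $H$, its
generators, $w$ and $b$.

\begin{lem}
  \label{lem_loop}
  Let $H=\langle\cA_r\rangle$ be hyperbolic and convex, let $w\in H$ have
  infinite order, and let $b'\geq0$.  There exist positive integers $M$
  and $n_0$ such that the following holds in every $\kappa$-bounded
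  partial action.  Suppose that $u$ is a geodesic word, that $x\cdot u$ is
  defined, and that the path from $1$ labeled by $u$ passes within $b'$ of
  both $g$ and $gw^m$, where $|m|\geq M$.  Then for every $n\in n_0\ZZ$
  there is a word $u'$ over $\cA_r$ such that
  \[x\cdot u'=x\cdot u\qquad\text{and}\qquad u'=gw^ng^{-1}u\text{ in }H\;.
  \]
\end{lem}

\begin{proof}
  Let $P$ be a subpath joining a vertex within $b'$ of $g$ to a vertex
  within $b'$ of $gw^m$.  By the Morse lemma, each vertex of $P$ can be
  written as $gw^it$ with $|t|\leq b''$, where $b''$ depends only on $H$,
  $w$ and $b'$.  Choose such an expression for each vertex, and let $T$ be
  the number of elements of length at most $b''$.  Then a single $t$ is
  used for at least $|P|/T$ of the vertices.  Cutting $u$ at all of the
  vertices which use this $t$, we obtain
  \[u=u_0u_1\cdots u_\ell u_{\ell+1}\;,
  \]
  where $\ell+1\geq|P|/T$, the word $u_0$ represents some $gw^it$, and
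  $u_1,\ldots,u_\ell$ are nonempty words representing powers of
  $t^{-1}wt$.

  By choosing $M$ large we can make $|P|$, and hence $\ell$, as large as
  we please.  The total length of $u_1,\ldots,u_\ell$ is at most
  $|P|\leq2T\ell$, so at least half of these words have length at most
  $4T$.  Let $\kappa_0$ be the maximum of $\kappa$ on the finitely many
  words over $\cA_r$ of length at most $4T$.  If $M$ is large enough, then
  one such word $y$ occurs at least $\kappa_0$ times among
  $u_1,\ldots,u_\ell$.

  Now, $u_1,\ldots,u_\ell$ commute in $H$.  Hence by permuting them we
  obtain another geodesic word for $u$, which begins with
  $u_0y^{\kappa_0}$.  By convexity $x\cdot u_0y^{\kappa_0}$ is defined,
  and therefore $y^j$ fixes $x\cdot u_0$ for some $1\leq j\leq\kappa_0$.

  Write $y=t^{-1}w^dt$ in $H$.  Since $y$ is a nonempty geodesic word,
  $d\neq0$.  Since $|w^d|\leq4T+2b''$, we have $|d|\leq d_0$ for some
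  $d_0$ depending only on $H$, $w$ and $b'$.  Let $n_0=(d_0\kappa_0)!$.
  If $n\in n_0\ZZ$ then $n/d$ is a multiple of $j$, so $y^{n/d}$ fixes
  $x\cdot u_0$.  Moreover $u_0y^{n/d}u_0^{-1}=gw^ng^{-1}$ in $H$.  Thus
  $u'=u_0y^{n/d}u_1\cdots u_{\ell+1}$ is as required.
\end{proof}

\begin{prop}
  \label{prop_quotient}
  Let $H=\langle\cA_r\rangle$ be non-elementary hyperbolic and convex, and
  let $h\in H$ have infinite order.  Then the quotient of $H$ by the
  normal closure of some positive power of $h$ is hyperbolic and convex.
\end{prop}

\begin{proof}
  Take $w$ and $b$ from Theorem~\ref{thm_green}.  By the Morse lemma and
  slimness of triangles, there is a constant $b'$ with the following
  property: if one side of a geodesic triangle passes within $b$ of both
  $g$ and $gw^m$, then each $gw^i$ with $i$ between $0$ and $m$ lies
  within $b'$ of one of the other two sides.  Let $M$ and $n_0$ be given
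  by Lemma~\ref{lem_loop} for this $b'$.  We shall show that
  $\bar H=H/\ncl{w^n}$ is convex whenever $n$ is a sufficiently large
  multiple of $n_0$.  Note that $b'$ and $M$ do not depend on $n$.

  Suppose that $x\cdot u$ is defined, that $u=v$ in $\bar H$, and that $v$
  is geodesic in $\bar H$.  Then $v$ is also geodesic in $H$.  We are free
  to replace $u$ by any word which has the same value in $\bar H$ and
  sends $x$ to the same point.  Make this replacement so that the element
  $z=uv^{-1}$ of $H$ is as short as possible.  Since $H$ is convex, we may
  also suppose that $u$ is geodesic in $H$.  If $z=1$ then the convexity
  of $H$ gives $x\cdot v=x\cdot u$, and we are done.

  Suppose instead that $z\neq1$.  Fix a geodesic from $1$ to $z$, and let
  $g$ and $m$ be as in Theorem~\ref{thm_green}.  Exchanging $w$ with
  $w^{-1}$ if necessary, we may suppose that $0.9n\leq m\leq n$.  We have
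  \[|z|\geq|g|+|w^m|+|w^{-m}g^{-1}z|-4b\;,
  \]
  and $gw^{-n}g^{-1}z=g\cdot w^{m-n}\cdot w^{-m}g^{-1}z$.  Hence by
  \eqref{eqn_length}, for large $n$ we have
  \begin{equation}
    \label{eqn_shorter}
    |gw^{-n}g^{-1}z|\leq|z|-0.8\lambda n+O(1)<|z|\;.
  \end{equation}

  Complete our geodesic to a triangle using the path from $1$ labeled by
  $u$ and the path from $z$ labeled by $v$.  Each $gw^i$ with
  $0\leq i\leq m$ lies within $b'$ of one of these two paths.  Suppose
  that $gw^i$ and $gw^{i+j}$, where $0\leq j\leq m$, both lie within $b'$
  of the path labeled by $v$.  This path remains geodesic in $\bar H$,
  where $w^j=w^{j-n}$, and so
  \[|w^j|\leq|w^{j-n}|+4b'\;.
  \]
  By \eqref{eqn_length} this gives $j\leq n/2+O(1)$, which is at most
  $0.6n$ for large $n$.  Hence at least $0.3n$ of the points $gw^i$ lie
  within $b'$ of the path labeled by $u$.  For large $n$, two of their
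  exponents differ by at least $M$.

  Lemma~\ref{lem_loop} now provides a word $u'$ with $x\cdot u'=x\cdot u$
  and $u'=gw^{-n}g^{-1}u$ in $H$.  Then $u'=u$ in $\bar H$, while by
  \eqref{eqn_shorter} the element $u'v^{-1}$ is shorter than $z$.  This
  contradicts the choice of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_complete}]
  List all words as $y_1,y_2,\ldots$ in such a way that $y_r$ is a word
  over $\cA_r$.  We define nontrivial convex hyperbolic groups
  $H_r=\langle\cA_r\rangle$.  Let $H_1$ be infinite cyclic; it is convex
  by free reduction.  Given $H_r$, the group
  $H_r*\langle a_{r+1}\rangle$ is non-elementary hyperbolic, and it is
  convex by Lemma~\ref{lem_free}.  If $y_r$ has finite order in this
  group, we take it to be $H_{r+1}$.  Otherwise, we obtain $H_{r+1}$ from
  it by killing a power of $y_r$ as in Proposition~\ref{prop_quotient}.
  In either case $a_{r+1}\neq1$ in $H_{r+1}$.

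  The direct limit $G$ of the groups $H_r$ is a torsion group.  A word
  which is trivial in $G$ is trivial in some $H_r$, and so the conclusion
  follows from the convexity of $H_r$.
\end{proof}

\section{Universal actions}

In this section, we derive Theorem~A from Theorem~\ref{thm_rigid} and
apply it to the examples mentioned in the introduction.  We then derive
Theorem~B from Theorem~\ref{thm_complete}.

\begin{cor}[Theorem~A]
  \label{cor_A}
  If a Borel action of the countable group $G$ induces a universal, weakly
  universal, or measure universal equivalence relation $E_G$, then some
  finitely generated subgroup of $G$ involves every finite group.
\end{cor}

\begin{proof}
  In each case there is a conull Borel set $X\subset K$ and a
  countable-to-one Borel homomorphism $f$ from the restriction of
  $E_\Gamma$ to $X$ into $E_G$.  We may shrink $X$ to be
  $\Gamma$-invariant, and extend $f$ by a constant on its complement.  The
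  preimage of each $E_G$-class meets $X$ in a countable set, so
  $\Gamma\actson K$ is not $E_G$-ergodic.  Now apply
  Theorem~\ref{thm_rigid}.
\end{proof}

\begin{cor}
  \label{cor_examples}
  Let $G$ be a countable group of one of the following kinds:
  \begin{enumerate}
  \item a group satisfying a nontrivial law, such as a free Burnside
    group;
  \item a torsion group with no element of order $p$ for some prime $p$;
  \item a group of increasing homeomorphisms of $\RR$, each of which is
    piecewise in $\PSL_2(\RR)$ with finitely many pieces.
  \end{enumerate}
  Then no Borel action of $G$ induces a universal, weakly universal, or
  measure universal equivalence relation.
\end{cor}

\begin{proof}
  It suffices to find a finite group which is not involved in $G$.  In
  case (1), the law holds in every group involved in $G$, but it fails in
  some finite group because free groups are residually finite.  In case
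  (2), the cyclic group of order $p$ is not involved in $G$.

  In case (3), we follow the argument of Brin and Squier \cite{bs} as
  adapted in \cite{monod}.  Suppose that $\pi\colon H\to Q$ is a
  surjection from a subgroup $H\leq G$ onto a nonabelian finite simple
  group.  We may take $H$ to be finitely generated.  The points moved by
  $H$ then form finitely many disjoint open intervals $I_1,\ldots,I_m$,
  each invariant under $H$.  Point stabilizers in $\PSL_2(\RR)$ are
  metabelian, so each element of the second derived subgroup $H''$ is the
  identity near both ends of each $I_i$.

  Let $N_i$ consist of the elements of $H''$ which fix
  $I_1\cup\cdots\cup I_i$ pointwise.  Then $N_i$ is normal in $H$, and
  $\pi(N_0)=Q$.  Suppose that $i<m$ and $\pi(N_i)=Q$, and choose a
  finitely generated $A\leq N_i$ with $\pi(A)=Q$.  The points of $I_{i+1}$
  moved by $A$ lie in a compact subinterval.  Since $H$ has no fixed point
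  in $I_{i+1}$, some $h\in H$ moves this subinterval off of itself.  Then
  $[A,hAh^{-1}]$ is contained in $N_{i+1}$ and maps onto $[Q,Q]=Q$.  By
  induction $\pi(N_m)=Q$, which is absurd since $N_m=1$.
\end{proof}

For Theorem~B, we must present an arbitrary countable Borel equivalence
relation by a $\kappa$-bounded partial action, where $\kappa$ is fixed in
advance.  As in the construction of aperiodic colorings \cite{std}, we
break up each possible period using its own set of markers.  The following
lemma is standard; the point is that the length $2N$ is independent of the
transformation and of the measure.

\begin{lem}
  \label{lem_markers}
  Let $T$ be a Borel automorphism of a standard Borel space $X$, let $\nu$
  be a Borel probability measure on $X$, and let $N\geq2$.  There is a
  Borel set $A$ with $\nu(A)\leq1/N$ such that whenever the $T$-orbit of
  $x$ has at least $2N$ points, the set $\{T^ix\mid0\leq i<2N\}$ meets
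  both $A$ and its complement.
\end{lem}

\begin{proof}
  On the union of the orbits with at least $2N$ points, consider the graph
  joining $x$ to $T^{\pm i}x$ for $0<i<N$.  By \cite[Section~4]{kst}, it
  has a Borel maximal independent set $B$.  The sets
  $B,TB,\ldots,T^{N-1}B$ are pairwise disjoint.  Each of them meets every
  string of $2N$ consecutive points in these orbits, and none contains two
  consecutive points.  Let $A$ be one of least measure.
\end{proof}

\begin{cor}[Theorem~B]
  \label{cor_B}
  There is a two-generator torsion group $G$ such that the shift action
  $G\actson(2^\NN)^G$ induces a measure universal equivalence relation.
\end{cor}

\begin{proof}
  Let $\Lambda$ be the free group on $t_1,t_2,\ldots$, and fix a bijection
  $\gamma\mapsto N_\gamma$ from $\Lambda$ onto $\{2,4,8,\ldots\}$.  We
  identify $\cA$ with the countable set of triples $(i,J,J')$, where
  $i\geq1$ and $J,J'$ are finite subsets of $\Lambda$.  For a word $u$,
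  let $\bar u\in\Lambda$ be obtained by replacing each letter $(i,J,J')$
  by $t_i$, and set $\kappa(u)=2N_{\bar u}$.  Apply
  Theorem~\ref{thm_complete} to this $\kappa$.  By a theorem of Phillips
  \cite{phillips}, every countable torsion group embeds into a
  two-generator torsion group.  Let $G$ be such a group containing the
  group that we have just obtained.

  Now let $E$ be a countable Borel equivalence relation on $X$, and let
  $\nu$ be a Borel probability measure on $X$.  By \cite{feldmanmoore},
  $E$ is induced by a Borel right action of $\Lambda$.  Replacing $\nu$ by
  a weighted average of its translates, we may suppose that it is
  quasi-invariant.  For $\gamma\in\Lambda$, let $A_\gamma$ be given by
  Lemma~\ref{lem_markers} for the map $x\mapsto x\gamma$ and the number
  $N_\gamma$.  Since $\sum_\gamma\nu(A_\gamma)\leq1$, the Borel--Cantelli
  lemma yields an invariant conull Borel set $X_0$ on which
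  \[J(x)=\{\gamma\in\Lambda\mid x\in A_\gamma\}
  \]
  is always finite.  Define a partial action on $X_0$ by letting the
  letter $(i,J,J')$ send $x$ to $xt_i$, provided that $J(x)=J$ and
  $J(xt_i)=J'$.  Then $x\cdot u=x\bar u$ whenever the left side is
  defined.  Moreover, for $x,y\in X_0$ we have $x\mathrel{E}y$ iff
  $y=x\cdot u$ for some word $u$.

  \begin{claim*}
    This partial action is $\kappa$-bounded.
  \end{claim*}

  \begin{claimproof}
    Suppose that $u$ is nonempty and $x\cdot u^{\kappa(u)}$ is defined,
    and let $\gamma=\bar u$.  The first symbol of $u$ can be applied to
    $x\gamma^i$ for every $0\leq i<2N_\gamma$, so $J$ takes the same value
    at all of these points.  In particular, either all or none of them lie
    in $A_\gamma$.  By the choice of $A_\gamma$, the
    $\langle\gamma\rangle$-orbit of $x$ has fewer than $2N_\gamma$ points.
    Hence $x\cdot u^j=x$ for some $1\leq j<\kappa(u)$.
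  \end{claimproof}

  Finally, define $f\colon X_0\to(X_0\sqcup\{*\})^G$ by
  \[f(x)(g)=\begin{cases}
    x\cdot u&\text{if $u$ represents $g$ and $x\cdot u$ is defined,}\\
    *&\text{if there is no such word $u$.}
  \end{cases}
  \]
  To see that this is well-defined, suppose that $u$ and $u'$ are two such
  words.  Then $(x\cdot u)\cdot u^{-1}u'$ is defined and $u^{-1}u'=1$ in
  $G$, so $x\cdot u'=x\cdot u$ by Theorem~\ref{thm_complete}.  Clearly $f$
  is Borel.

  If $y=x\cdot v$ and $v$ represents $h\in G$, then $f(y)(g)=f(x)(hg)$ for
  all $g\in G$; that is, $f(y)$ is a shift of $f(x)$.  Conversely, if this
  identity holds for some $h$, then $y=f(y)(1)=f(x)(h)$ and so
  $x\mathrel{E}y$.  After embedding $X_0\sqcup\{*\}$ into $2^\NN$, we have
  the desired reduction on $X_0$.
\end{proof}

\begin{rem}
  The measure was used only to make the sets $J(x)$ finite.  For any
  $\kappa$, the last part of the proof reduces the relation generated by a
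  $\kappa$-bounded Borel partial action to the shift of a torsion group.
  Conversely, an action of a torsion group generated by $\cA$ is
  $\kappa$-bounded when $\kappa(u)$ is the order of $u$.  Thus there is an
  action universal torsion group if and only if some universal countable
  Borel equivalence relation is generated by a $\kappa$-bounded Borel
  partial action, for some $\kappa$.
\end{rem}

\end{document}
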